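\documentclass{amsart}
\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmMain}{Theorem}
\renewcommand{\thethmMain}{\Alph{thmMain}}
\newtheorem{corMain}[thmMain]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newenvironment{summary}{\begin{quote}\small}{\end{quote}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Center}{Z}
\DeclareMathOperator{\diam}{diam}
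\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{Finite Symmetry Groups of Manifolds with Bounded Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Csik\'os, Pyber and Szab\'o asked whether the finite groups acting on a compact manifold are nilpotent of class at most $2$ up to bounded index. We prove this for isometry groups of metrics with bounded sectional curvature and bounded diameter, assuming nothing about the volume. If the outer action on the fundamental group is trivial, the index depends only on the dimension and the diameter bound. Arbitrary actions are covered under a mild finiteness condition on the fundamental group.

Conversely, all finite groups of class at most $2$ and rank at most $r$ act freely on one manifold, preserving metrics with uniformly bounded curvature and diameter. Hence the families of finite groups arising in this setting are exactly those acting birationally on one complex variety. The question without curvature bounds is not settled here.
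\end{abstract}

\maketitle

\section{Introduction}

We begin with one notion for groups and one for metrics.

\begin{defn}\label{defn:almost}
A family of finite groups is \emph{almost of class two} if there is an integer $J$ such that each member has a normal subgroup of index at most $J$ that is nilpotent of class at most $2$. The \emph{rank} of a finite group is the least $r$ such that each of its subgroups has $r$ generators.
\end{defn}

Passing to normal cores shows that the word `normal' may be dropped.

\begin{defn}\label{defn:bounded}
A closed connected Riemannian manifold $M$ is \emph{$D$-bounded} if $|\sec|\leq 1$ and $\diam(M)\leq D$. An action of a group $G$ on $M$ is \emph{inner} if the induced morphism $G\to\Out(\pi_1(M))$ is trivial.
\end{defn}

A $D$-bounded manifold may have arbitrarily small volume. Every subgroup of the identity component of the diffeomorphism group acts in an inner way.

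\subsection{Upper bounds and Theorems \ref{thm:inner} and \ref{thm:general}}

The finite groups acting on a given compact manifold are limited by the first statement below. The second shows that many groups do act.

\begin{thm}[\cite{CPS22}, \cite{CMPS21}]\label{thm:CPS}
The finite groups acting faithfully on a compact manifold have bounded rank and have nilpotent normal subgroups of bounded index.
\end{thm}

\begin{thm}[\cite{Sza23}]\label{thm:Szabo}
For every $r$, there are a compact manifold $M$ and a complex variety $X$ such that every finite nilpotent group of class at most $2$ and rank at most $r$ embeds in both $\operatorname{Diff}(M)$ and $\Bir(X)$.
\end{thm}

For varieties, Theorem~\ref{thm:Szabo} is sharp by a theorem of Guld \cite{Gul20}. For manifolds, its sharpness is the following problem.

\begin{question}[\cite{CPS22}]\label{q:CPS}
Are the finite subgroups of the diffeomorphism group of a compact manifold almost of class two?
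\end{question}

Our main results give an affirmative answer for groups that preserve a $D$-bounded metric. The metric may vary with the group. In the first result the manifold may vary as well.

\begin{thmMain}[Inner actions]\label{thm:inner}
For every $n$ and $D$, there is an integer $J(n,D)$ with the following property. If $G$ is a finite group of isometries of a $D$-bounded $n$-manifold and its action is inner, then $G$ has a normal subgroup of index at most $J(n,D)$ that is nilpotent of class at most $2$.
\end{thmMain}

For arbitrary actions, we use the following condition on a group $\pi$:
\begin{equation}\label{eq:star}\tag{$*$}
\text{$\pi$ has a largest finitely generated nilpotent normal subgroup.}
\end{equation}
It holds for virtually polycyclic groups and for groups without non-trivial abelian normal subgroups. It also holds for subgroups of $\GL_k(\Z)$, whose locally nilpotent subgroups are polycyclic by theorems of Zassenhaus and Mal'cev.

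\begin{thmMain}[Arbitrary actions]\label{thm:general}
Fix $n$, $D$ and a group $\pi$ satisfying \eqref{eq:star}. The finite groups of isometries of all $D$-bounded $n$-manifolds with fundamental group $\pi$ form a family that is almost of class two.
\end{thmMain}

Thus a counterexample to Question~\ref{q:CPS} on a manifold whose fundamental group satisfies \eqref{eq:star} must be geometrically wild: $\max|\sec|\cdot\diam^2$ is unbounded for every choice of invariant metrics.

\begin{exmp}[The bound must depend on $\pi$]
Fix $c\geq3$. For a prime $p$, the group $\UT_{c+1}(\F_p)$ has class $c$ and no proper subgroup of index less than $p$. It is the deck group of a congruence cover of the nilmanifold $\UT_{c+1}(\Z)\backslash\UT_{c+1}(\R)$. This nilmanifold is almost flat, so the cover has an invariant $1$-bounded metric. Hence `inner' cannot be omitted from Theorem~\ref{thm:inner}.
\end{exmp}

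\begin{rem}[Brief history]\label{rem:history}
Ghys conjectured that the finite groups acting on a compact manifold are abelian up to bounded index. Csik\'os, Pyber and Szab\'o \cite{CPS14} disproved this with Heisenberg groups, adapting an algebro-geometric example of Zarhin. Mundet~i~Riera \cite{MiR17} and Szab\'o \cite{Sza23} enlarged the supply of class $2$ examples. Question~\ref{q:CPS} was answered affirmatively for closed $4$-manifolds by Mundet~i~Riera and S\'aez-Calvo \cite{MS22}.

On the Riemannian side, Kapovitch, Petrunin and Tuschmann \cite{KPT10} proved that fundamental groups of almost non-negatively curved manifolds are nilpotent up to bounded index. They conjectured that the torsion can be taken to be central, and proved this for certain towers of bundles \cite{KPT18}. The use of nilpotent fibrations to control fundamental groups under two-sided curvature bounds goes back to Rong \cite{Ron96}. Proposition~\ref{prop:N} is an equivariant form of this idea. The link between central torsion and Question~\ref{q:CPS} is Lemma~\ref{lem:classTwo}.
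\end{rem}

\begin{rem}[What is not proved]
These results fall short of Question~\ref{q:CPS} itself, since they assume a curvature bound. We do not know whether \eqref{eq:star} can be removed from Theorem~\ref{thm:general} when the manifold is fixed. Nor can we drop the upper curvature bound. It is used only in Proposition~\ref{prop:N}, whose one-sided version would imply the conjecture of Fukaya and Yamaguchi \cite{FY92} on non-negatively curved manifolds. See \cite{Wie26} for recent progress on that conjecture.
\end{rem}

\subsection{Sharpness and Theorem \ref{thm:construction}}

The manifold part of Theorem~\ref{thm:Szabo} can be refined so that it meets the hypotheses above.

\begin{thmMain}[Construction]\label{thm:construction}
For every $r\geq1$, there are $\nu$ and $D$ such that
\[
M_r=\big(\T^{2r}\times\U(\nu)\big)^r
\]
has the following property. Let $G$ be a finite nilpotent group of class at most $2$ and rank at most $r$, and let $0<\eta\leq 1$. Then $M_r$ carries a metric with $-\eta\leq\sec\leq1$ and $\diam\leq D$, together with a free, inner, isometric action of $G$.
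\end{thmMain}

Together, the theorems give a classification.

\begin{corMain}\label{cor:classification}
For a family $\mathcal F$ of finite groups, the following are equivalent.
\begin{enumerate}
\item $\mathcal F$ has bounded rank and is almost of class two.
\item There are a number $D$ and a closed connected manifold $M$, with $\pi_1(M)$ satisfying \eqref{eq:star}, such that every member of $\mathcal F$ is a group of isometries of some $D$-bounded metric on $M$.
\item There is a complex variety $X$ such that every member of $\mathcal F$ embeds in $\Bir(X)$.
\end{enumerate}
\end{corMain}

\subsection{Structure of the paper and overview of ideas}

Section~\ref{sec:groups} contains the group theory.

In Section~\ref{sec:upper}, we lift the action to an iterated frame bundle, where it is free. The quotient fibres over one of finitely many manifolds, and the fibres are infranilmanifolds. The fundamental group of a fibre yields a nilpotent group that maps onto a bounded index subgroup of $G$. Its torsion is central, because the relations imposed on it come from the second homotopy group of the base. For inner actions, Schur's theorem shows that commutators in $G$ lift to torsion elements, which gives class $2$.

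In Section~\ref{sec:construction}, we follow the strategy of \cite{MiR17} and \cite{Sza23} and complete an equivariant line bundle over a torus to a trivial vector bundle. The new point is that the complement can be chosen to be a sum of line bundles. The structure group is then a torus, and shrinking this torus keeps the curvature bounded.

\subsection{Notation}

We write $\Center(G)$ for the centre of $G$ and $[x,y]=xyx^{-1}y^{-1}$. The torus $\R^k/\Z^k$ is denoted by $\T^k$. For a closed connected oriented Riemannian manifold $X$, we write $FX$ for the bundle of oriented orthonormal frames. It carries the canonical metric determined by the Levi-Civita connection and a fixed bi-invariant metric on the structure group.

If a group $G$ acts faithfully on $M$, then $E(M,G)$ denotes the group of all lifts of elements of $G$ to the universal cover. It sits in the exact sequence
\[
1\to\pi_1(M)\to E(M,G)\to G\to1 .
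\]
The action is inner exactly when $E(M,G)$ acts on $\pi_1(M)$ by inner automorphisms. For a free action of a finite group, $E(M,G)=\pi_1(M/G)$.

\section{Group theory}\label{sec:groups}

\begin{summary}
We show that central torsion forces class two for inner actions, and we prepare the reduction of arbitrary actions to inner ones. Then we embed groups of class two into products of theta groups.
\end{summary}

\begin{lem}[Central torsion gives class two]\label{lem:classTwo}
Let $1\to\pi\to E\to G\to1$ be exact with $G$ finite, and suppose that $E$ acts on $\pi$ by inner automorphisms. Let $N$ be a normal subgroup of $E$ whose elements of finite order all lie in $\Center(N)$. Then the image $H$ of $N$ in $G$ is nilpotent of class at most $2$.
\end{lem}

\begin{proof}
Let $C$ be the centraliser of $\pi$ in $E$. By assumption, $E=\pi C$. The subgroup $C\cap\pi$ is central in $C$ and has finite index. So $[C,C]$ is finite by Schur's theorem.

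Take $x,y\in N$ and write $x=\gamma c$ and $y=\gamma'c'$, with $\gamma,\gamma'\in\pi$ and $c,c'\in C$. Since $\gamma$ commutes with $C$, we have
\[
[x,c']=[c,c'].
\]
The left side lies in $N$ by normality, and the right side has finite order. Hence this element is central in $N$. Its image in $G$ is the commutator of the images of $x$ and $y$. Thus every commutator of $H$ is central in $H$.
\end{proof}

\begin{lem}\label{lem:automorphisms}
Let $\pi$ be finitely generated, and let $F$ be a finitely generated nilpotent characteristic subgroup. Let $\mathcal A$ be the group of automorphisms of $\pi$ inducing the identity on $\pi/F$. Let $\mathcal I\lhd\mathcal A$ consist of the conjugations by elements of $F$. Then the finite subgroups of $\mathcal A/\mathcal I$ have bounded order.
\end{lem}

\begin{proof}
Restriction to $F$ gives a morphism $\mathcal A/\mathcal I\to\Out(F)$. The outer automorphism group of a polycyclic group embeds in some $\GL_k(\Z)$ \cite{Weh94}. So the finite subgroups of $\Out(F)$ have bounded order by Minkowski's theorem.

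The kernel of this morphism is a quotient of $\mathcal A_0=\{\alpha\in\mathcal A:\alpha|_F=\mathrm{id}\}$. For $\alpha\in\mathcal A_0$ and $\gamma\in\pi$, the elements $\gamma$ and $\alpha(\gamma)$ act in the same way on $F$ by conjugation. Hence $\gamma^{-1}\alpha(\gamma)\in\Center(F)$. If $\gamma_1,\dots,\gamma_s$ generate $\pi$, then
\[
\mathcal A_0\to\Center(F)^s,\qquad\alpha\mapsto\big(\gamma_j^{-1}\alpha(\gamma_j)\big)_{j=1}^s
\]
is an injective morphism. So the kernel is a finitely generated abelian group, and its finite subgroups also have bounded order.
\end{proof}

A central extension of a finite abelian group by $\U(1)$ is determined up to isomorphism by its commutator pairing, because $\U(1)$ is divisible. This justifies the next definition, which is the compact form of the one in \cite{Mum66}.

\begin{defn}[Theta group]\label{defn:theta}
For a tuple $\delta=(d_1,\dots,d_r)$ of positive integers, put $K(\delta)=\bigoplus_{j}(\Z/d_j\Z)^2$. Let $\Theta(\delta)$ be the central extension of $K(\delta)$ by $\U(1)$ with commutator pairing
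\[
\big((a_j,b_j)_j,\,(a'_j,b'_j)_j\big)\mapsto\exp\Big(2\pi i\sum_j\frac{a_jb'_j-b_ja'_j}{d_j}\Big).
\]
\end{defn}

The next lemma is a version of the embedding theorem used in \cite{Sza23}. We include a short proof.

\begin{lem}\label{lem:embedding}
Every finite nilpotent group $G$ of class at most $2$ and rank at most $r$ embeds in $\Theta(\delta_1)\times\dots\times\Theta(\delta_r)$ for suitable $r$-tuples $\delta_1,\dots,\delta_r$.
\end{lem}

\begin{proof}
Let $\chi\colon\Center(G)\to\U(1)$ be a character, and set
\[
G_\chi=(G\times\U(1))\big/\{(z,\chi(z)^{-1}):z\in\Center(G)\}.
\]
This is a central extension of the abelian group $G/\Center(G)$ by $\U(1)$. Since $\U(1)$ is divisible, $\Center(G_\chi)=\U(1)\times R$ for some finite group $R$. Then $G_\chi/R$ is a central extension by $\U(1)$ of an abelian group of rank at most $r$, and its commutator pairing is non-degenerate.

A finite abelian group with a non-degenerate alternating pairing is an orthogonal sum of standard planes $(\Z/d\Z)^2$, and here at most $r$ planes are needed. Thus $G_\chi/R\cong\Theta(\delta)$ for some $\delta$. The resulting morphism $G\to\Theta(\delta)$ restricts to $\chi$ on $\Center(G)$.

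Now choose $r$ characters of $\Center(G)$ whose kernels intersect trivially. The product of the corresponding morphisms is injective on $\Center(G)$. Every non-trivial normal subgroup of a nilpotent group meets the centre non-trivially, so the product is injective.
\end{proof}

\section{Bounded geometry and Theorems \ref{thm:inner} and \ref{thm:general}}\label{sec:upper}

\subsection{Smoothing and fibrations}

\begin{summary}
We state the two results from collapsing theory on which the upper bounds rest.
\end{summary}

\begin{thm}[Smoothing; \cite{BMR84}, {\cite[Theorem~1.12]{CFG92}}]\label{thm:smoothing}
For every $n$, there are constants $A_0,A_1,\dots$ with the following property. If $g$ is a metric with $|\sec|\leq1$ on a closed $n$-manifold, then there is a metric $g'$, invariant under all isometries of $g$, such that $\frac12g\leq g'\leq2g$ and $|\nabla^j\Rm_{g'}|\leq A_j$ for all $j\geq 0$.
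\end{thm}

\begin{thm}[Fibration of frame bundles; \cite{Fuk87}, \cite{Fuk88}, \cite{CFG92}]\label{thm:fibration}
Let $X_i$ be closed connected oriented Riemannian $m$-manifolds. Suppose that their diameters are bounded and that, for each $j\geq0$, the norms $|\nabla^j\Rm|$ are bounded uniformly in $i$. After passing to a subsequence, there are a closed connected Riemannian manifold $Y$ and $2$-Lipschitz smooth fibre bundle projections
\[
f_i\colon FX_i\to Y
\]
whose fibres are connected infranilmanifolds. The base or the fibres may be points.
\end{thm}

We also use the standard fact that the fundamental group of an infranilmanifold has a finitely generated, torsion-free, nilpotent characteristic subgroup whose index is bounded in terms of the dimension. This is its Fitting subgroup; see \cite{Dek96}.

\subsection{A nilpotent normal subgroup with central torsion}

\begin{summary}
For an arbitrary finite group of isometries, we find a subgroup of $E(M,G)$ as in Lemma~\ref{lem:classTwo} whose image in $G$ has bounded index.
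\end{summary}

\begin{prop}\label{prop:N}
For every $n$ and $D$, there is an integer $J(n,D)$ with the following property. If $G$ is a finite group of isometries of a $D$-bounded $n$-manifold $M$, then $E(M,G)$ has a finitely generated nilpotent normal subgroup $N$ such that
\begin{enumerate}
\item every element of finite order in $N$ lies in $\Center(N)$, and
\item the image of $N$ in $G$ has index at most $J(n,D)$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to show that every sequence $(M_i,G_i)$ of such pairs has a subsequence along which suitable subgroups $N_i$ exist with bounded index in (2). Below, `bounded' means bounded independently of $i$.

\emph{Step 1: reductions.}
Replace $M_i$ by the unit sphere bundle of the flat bundle $\det TM_i\oplus\R^3$. This manifold is locally isometric to $M_i\times S^3$ and has bounded diameter. It has a canonical orientation, and $G_i$ acts on it by orientation-preserving isometries. The fibre $S^3$ is simply connected, so $E_i=E(M_i,G_i)$ is unchanged. We may therefore assume that $M_i$ is oriented of dimension at least $3$ and that $G_i$ preserves the orientation. By Theorem~\ref{thm:smoothing}, we may also assume that each covariant derivative of the curvature is bounded.

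\emph{Step 2: frame bundles.}
Put $P_i=FM_i$ and $Q_i=FP_i$. These are connected manifolds of bounded diameter, and each covariant derivative of the curvature of $P_i$ is bounded. An isometry of a connected manifold that fixes a frame is the identity. So $G_i$ acts freely on $P_i$, and it does so by orientation-preserving isometries.

Hence Theorem~\ref{thm:fibration} applies to the manifolds $X_i=P_i/G_i$, whose frame bundles are $Q_i/G_i$. Along a subsequence, we obtain $2$-Lipschitz fibre bundles
\[
f_i\colon Q_i/G_i\to Y
\]
over a fixed manifold $Y$. Let $\Gamma_i$ be the fundamental group of a fibre, and let $\widehat E_i=\pi_1(Q_i/G_i)$. We have the exact sequence
\begin{equation}\label{eq:homotopy}
\pi_2(Y)\xrightarrow{\ \partial\ }\Gamma_i\to\widehat E_i\to\pi_1(Y)\to1 .
\end{equation}
As for every fibration, the image of $\partial$ is central in $\Gamma_i$.

The equivariant projection $Q_i\to M_i$ induces a surjection $\widehat E_i\to E_i$ compatible with the maps to $G_i$. Its kernel equals the kernel of $\pi_1(Q_i)\to\pi_1(M_i)$. This kernel is finite, because $\pi_1(\SO(k))$ is finite for $k\geq3$.

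Let $\Gamma_i^0$ be the Fitting subgroup of $\Gamma_i$, and define $N_i$ to be its image in $E_i$. Then $N_i$ is finitely generated and nilpotent. The group $\widehat E_i$ acts on $\Gamma_i$ by automorphisms, and the map $\Gamma_i\to\widehat E_i$ intertwines this action with conjugation. Since $\Gamma_i^0$ is characteristic, $N_i$ is normal in $E_i$.

\emph{Step 3: the torsion is central.}
Suppose that the image of $\gamma\in\Gamma_i^0$ in $E_i$ has finite order. The kernel of $\widehat E_i\to E_i$ is finite, so some positive power $\gamma^k$ is trivial in $\widehat E_i$. By \eqref{eq:homotopy}, $\gamma^k$ lies in the image of $\partial$, so it is central in $\Gamma_i^0$. The quotient of a torsion-free nilpotent group by its centre is torsion-free. Hence $\gamma$ itself is central in $\Gamma_i^0$, which proves (1).

\emph{Step 4: the index is bounded.}
The index of $\Gamma_i^0$ in $\Gamma_i$ is bounded. So it suffices to bound the index $q_i$ of the image of $\Gamma_i$ in $G_i$. Since $G_i=\widehat E_i/\pi_1(Q_i)$, the sequence \eqref{eq:homotopy} shows that $q_i$ is also the index of the image of $\pi_1(Q_i)$ in $\pi_1(Y)$. If $Y$ is a point, then $q_i=1$.

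Otherwise, let $Y_i\to Y$ be the connected Riemannian cover of degree $q_i$ belonging to this image. The map $Q_i\to Y$ lifts to a $2$-Lipschitz submersion $Q_i\to Y_i$. The lift is onto, because $Q_i$ is compact and $Y_i$ is connected. Hence $\diam(Y_i)\leq D'$ for some $D'$ independent of $i$. Fix a ball $B$ of radius $D'+1$ in the universal cover of $Y$. It projects onto $Y_i$, so
\[
q_i\cdot\vol(Y)=\vol(Y_i)\leq\vol(B).
\]
Thus $q_i$ is bounded, which proves (2).
\end{proof}

\subsection{Proof of Theorems \ref{thm:inner} and \ref{thm:general}}

\begin{summary}
We combine Proposition~\ref{prop:N} with the lemmas of Section~\ref{sec:groups}.
\end{summary}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
Take $N$ from Proposition~\ref{prop:N}. Its image in $G$ is normal and has index at most $J(n,D)$. By Lemma~\ref{lem:classTwo}, this image is nilpotent of class at most $2$.
\end{proof}

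\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $G$ be a finite group of isometries of a $D$-bounded $n$-manifold $M$ with $\pi_1(M)=\pi$. Let $F$ be the largest finitely generated nilpotent normal subgroup of $\pi$. It is characteristic, so Lemma~\ref{lem:automorphisms} applies. Let $b$ bound the orders of the finite subgroups of $\mathcal A/\mathcal I$. This number depends only on $\pi$.

Take $N$ from Proposition~\ref{prop:N}, and let $H=N/(N\cap\pi)$ be its image in $G$. The group $N\cap\pi$ is finitely generated, nilpotent and normal in $\pi$, so it lies in $F$. Both $N$ and $\pi$ are normal in $E(M,G)$, so
\[
[N,\pi]\subseteq N\cap\pi\subseteq F.
\]
Conjugation therefore defines a morphism $N\to\mathcal A$, which descends to $H\to\mathcal A/\mathcal I$.

The kernel $H_1$ of this last morphism has index at most $b$ in $H$, and its action on $M$ is inner. By Theorem~\ref{thm:inner}, $H_1$ has a subgroup of class at most $2$ and index at most $J(n,D)$. The index of this subgroup in $G$ is at most $b\cdot J(n,D)^2$, and we take its normal core.
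\end{proof}

\section{Collapsing metrics and Theorem \ref{thm:construction}}\label{sec:construction}

Fix $r\geq1$ and a tuple $\delta=(d_1,\dots,d_r)$ of positive integers. Write $T=\T^{2r}$, with coordinates $x_1,y_1,\dots,x_r,y_r$. Let $u_j\in H^2(T;\Z)$ be the class of $dx_j\wedge dy_j$, and put $u_I=\prod_{j\in I}u_j$ for $I\subseteq\{1,\dots,r\}$. Note that $u_j^2=0$.

\subsection{Equivariant line bundles over a torus}

\begin{summary}
We list the line bundles over $T$ on which the theta group will act.
\end{summary}

Let $L$ be a Hermitian line bundle over $T$ with a unitary connection whose Chern form is $\omega=\sum_jd_j\,dx_j\wedge dy_j$. The pullback of $L$ by the translation by $v$ differs from $L$ by a flat bundle with holonomy $\lambda\mapsto\exp(\pm2\pi i\,\omega(v,\lambda))$. So this translation lifts to a connection-preserving unitary automorphism of $L$ exactly when $\omega(v,\Z^{2r})\subseteq\Z$.

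These translations form a copy of $K(\delta)$. Their lifts form a central extension of it by $\U(1)$ with commutator pairing $\exp(\pm2\pi i\,\omega)$. Either sign gives a group isomorphic to $\Theta(\delta)$, and we identify the group of lifts with $\Theta(\delta)$. This is the classical construction of \cite{Mum66}.

\begin{defn}
An \emph{admissible line bundle} is a Hermitian line bundle over $T$ with a unitary connection and a connection-preserving unitary action of $\Theta(\delta)$ that covers the translation action of $K(\delta)$.
\end{defn}

Put $d=\operatorname{lcm}(d_1,\dots,d_r)$. We use two kinds of admissible line bundles.
\begin{itemize}
\item The powers $L^t$, for $t\in\Z$.
\item Pullbacks along multiplication by $d$ on $T$. The group $K(\delta)$ acts on these by deck transformations. Their first Chern classes include every sum $\sum_ja_ju_j$ with all $a_j\in d^2\Z$.
\end{itemize}

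\subsection{Uniformisation by line bundles}

\begin{summary}
We complete $L$ to a trivial bundle whose rank is independent of $\delta$, using only admissible line bundles.
\end{summary}

The next lemma and its proof are taken from \cite{Sza23}.

\begin{lem}\label{lem:Waring}
There is an integer $R$, depending only on $r$, with the following property. For every $m\geq1$, there is a multiset $S$ of at most $R$ integers such that $1\in S$ and
\[
\sum_{t\in S}t^k\equiv0\pmod m\qquad\text{for }1\leq k\leq r.
\]
\end{lem}

\begin{proof}
By the Hilbert--Waring theorem, $m-1$ is a sum of a number of $k$th powers that is bounded in terms of $k$. Adding the term $1$ gives a multiset $S_k\ni1$ of bounded size whose $k$th power sum is $m$. Let $S$ be the multiset of all products $t_1\cdots t_r$ with $t_k\in S_k$. Each power sum of $S$ is the product of the corresponding power sums of the $S_k$, so it is divisible by $m$ for exponents $1,\dots,r$.
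\end{proof}

\begin{prop}[Uniformisation]\label{prop:uniformisation}
Put $\nu=R+3^r$. For every $\delta$, there are admissible line bundles $L_1=L,L_2,\dots,L_\nu$ whose direct sum is a trivial complex vector bundle.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:Waring} with $m=2^rd^{2r}$. Since $\ch(L^t)=\prod_j(1+td_ju_j)$, we get
\[
\ch\Big(\bigoplus_{t\in S}L^t\Big)=|S|+\sum_{I\neq\emptyset}m_Iu_I,
\qquad
m_I=\Big(\sum_{t\in S}t^{|I|}\Big)\prod_{j\in I}d_j .
\]
Each $m_I$ is divisible by $2^rd^{2r}$. We cancel these terms one at a time.

For $I\neq\emptyset$, choose integers $a_j\in d^2\Z$, for $j\in I$, with $2^{|I|-1}\prod_{j\in I}a_j=-m_I$. For each sign vector $\varepsilon\in\{\pm1\}^I$ with $\prod_j\varepsilon_j=1$, take an admissible line bundle with first Chern class $\sum_{j\in I}\varepsilon_ja_ju_j$. The character $\varepsilon\mapsto\prod_{j\in I'}\varepsilon_j$ is trivial on this group of sign vectors only for $I'=\emptyset$ and $I'=I$. Hence the Chern characters of these $2^{|I|-1}$ bundles add up to
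\[
\sum_{\varepsilon}\prod_{j\in I}(1+\varepsilon_ja_ju_j)=2^{|I|-1}-m_Iu_I .
\]

Add these bundles to $\bigoplus_{t\in S}L^t$ for every non-empty $I$. The result has rank at most $R+(3^r-1)/2$, and its Chern character is concentrated in degree $0$. Add copies of $L^0$ to reach rank $\nu$.

The group $K^0(T)$ is torsion-free, so the Chern character is injective on it and the sum is stably trivial. A stably trivial complex bundle of rank at least $\frac12\dim T$ is trivial \cite{Hus94}, and $\nu\geq r$.
\end{proof}

\subsection{Invariant metrics with bounded curvature}

\begin{summary}
We pass to the unitary frame bundle and shrink the orbits of the maximal torus.
\end{summary}

Let $\Delta\leq\U(\nu)$ be the diagonal torus. Give the flag manifold $\Delta\backslash\U(\nu)$ a normal homogeneous metric scaled so that $0\leq\sec\leq\frac12$. Let $h$ be the product of this metric with the standard flat metric of $T$, on
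\[
B=T\times(\Delta\backslash\U(\nu)).
\]
The Riemannian manifold $(B,h)$ depends only on $r$.

\begin{prop}\label{prop:metric}
For every $\delta$ and $0<\eta\leq1$, the group $\Theta(\delta)$ acts freely and isometrically on $T\times\U(\nu)$ for some metric with $-\eta\leq\sec\leq1$ and $\diam\leq\diam(B)+1$. Every element of finite order acts trivially on the fundamental group.
\end{prop}

\begin{proof}
Let $P\to T$ be the fibre product of the unit circle bundles of $L_1,\dots,L_\nu$ from Proposition~\ref{prop:uniformisation}. It is a principal $\Delta$-bundle with a connection form $\theta_P$. The group $\Theta(\delta)$ acts on $P$, commutes with $\Delta$ and preserves $\theta_P$. Define
\[
W=(P\times\U(\nu))/\Delta,\qquad\text{where } t\cdot(x,u)=(xt^{-1},tu).
\]
This is the unitary frame bundle of $\bigoplus_aL_a$. So $W$ is diffeomorphic to $T\times\U(\nu)$.

\emph{The action.}
Let $\Theta(\delta)$ act on $W$ through $P$. An element with a fixed point covers the trivial translation, so it is a scalar $z\in\U(1)$. This scalar acts on each fibre of $W\to T$ as left multiplication by a diagonal matrix whose first entry is $z$, since $L_1=L$. Hence $z=1$, and the action is free.

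Every element acts trivially on both ends of the exact sequence
\[
0\to\pi_1(\U(\nu))\to\pi_1(W)\to\pi_1(T)\to0 .
\]
So it acts unipotently on $\pi_1(W)\cong\Z^{2r+1}$, and it acts trivially if it has finite order.

\emph{The metric.}
Since $\Delta$ is abelian, its action on $P$ descends to $W$. This makes $W$ a principal $\Delta$-bundle $\rho\colon W\to B$. Choose a connection form $\theta_0$ for the bundle $\U(\nu)\to\Delta\backslash\U(\nu)$. The form $\theta_P+\theta_0$ on $P\times\U(\nu)$ descends to a $\Theta(\delta)$-invariant connection form $\theta$ for $\rho$. For $\epsilon>0$, set
\[
h_\epsilon=\rho^*h+\epsilon^2|\theta|^2 .
\]
The group $\Theta(\delta)$ acts on $B$ by translations of $T$, so it preserves $h_\epsilon$.

Cover $B$ by the interiors of finitely many closed balls over which $\rho$ is trivial. Over one of these balls, write $\theta=d\varphi+A$, where $\varphi$ is the fibre coordinate and $A$ is a vector-valued $1$-form on the ball. In the coordinate $y=\epsilon\varphi$ on the universal cover of the fibre, we have
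\[
h_\epsilon=h+|dy+\epsilon A|^2 .
\]
The coefficients do not depend on $y$, and they converge smoothly to those of $h+|dy|^2$ as $\epsilon\to0$. The limit metric has $0\leq\sec\leq\frac12$. Hence $-\eta\leq\sec\leq1$ for all sufficiently small $\epsilon$.

Finally, $\rho$ is a Riemannian submersion whose fibres have diameter $O(\epsilon)$. So $\diam(W,h_\epsilon)\leq\diam(B)+1$ for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:construction} and Corollary \ref{cor:classification}}

\begin{summary}
We take products of the actions just constructed and deduce the classification.
\end{summary}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Embed $G$ in $\Theta(\delta_1)\times\dots\times\Theta(\delta_r)$ by Lemma~\ref{lem:embedding}, and apply Proposition~\ref{prop:metric} to each factor. The product acts freely and isometrically on $M_r$ with the product metric. This metric has $-\eta\leq\sec\leq1$ and diameter at most $D=\sqrt r\,(\diam(B)+1)$. Each component of an element of $G$ has finite order, so $G$ acts trivially on $\pi_1(M_r)$.
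\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
Condition (2) implies (1) by Theorem~\ref{thm:general} and the rank bound in Theorem~\ref{thm:CPS}. Condition (3) implies (1) by Guld's theorem \cite{Gul20} that the finite subgroups of $\Bir(X)$ are almost of class two, together with the bound on their rank \cite[Remark~6.9]{PS14}.

Assume (1). Choose $r\geq1$ and $J$ such that every $G\in\mathcal F$ has rank at most $r$ and has a subgroup $H$ of class at most $2$ and index $j\leq J$. Let $H$ act on $M_r$ as in Theorem~\ref{thm:construction}. The space of $H$-equivariant maps $G\to M_r$ is a copy of $M_r^j$, and $G$ acts on it by isometries of the product metric.

This action is faithful. Indeed, an element acting trivially fixes every factor, so it lies in $H$, and $H$ acts faithfully on the factor of the trivial coset. Letting $G$ act trivially on $J-j$ further factors gives a faithful isometric action on $M_r^J$ for a $\sqrt JD$-bounded metric. The group $\pi_1(M_r^J)$ is finitely generated abelian, so it satisfies \eqref{eq:star}. This proves (2).

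The same construction, applied to the variety $X$ of Theorem~\ref{thm:Szabo}, embeds $G$ in $\Bir(X^J)$. This proves (3).
\end{proof}

\end{document}
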